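\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\nc}{\newcommand}
\nc{\fg}{\mathfrak g}
\nc{\fh}{\mathfrak h}
\nc{\fn}{\mathfrak n}
\nc{\fu}{\mathfrak u}
\nc{\fhg}{\hat{\fg}}
\nc{\fsl}{\mathfrak{sl}}
\nc{\fgl}{\mathfrak{gl}}
\nc{\osp}{\mathfrak{osp}}
\nc{\gout}{\fg_{\mathrm{out}}}
\nc{\cA}{\mathcal A}
\nc{\cC}{\mathcal C}
\nc{\cF}{\mathcal F}
\nc{\cH}{\mathcal H}
\nc{\cK}{\mathcal K}
\nc{\cV}{\mathcal V}
\nc{\cW}{\mathcal W}
\nc{\cX}{\mathcal X}
\nc{\CC}{\mathbb C}
\nc{\ZZ}{\mathbb Z}
\nc{\bt}{\boxtimes}
\nc{\ol}{\overline}
\nc{\veps}{\varepsilon}
\nc{\Hom}{\operatorname{Hom}}
\nc{\End}{\operatorname{End}}
\nc{\Ind}{\operatorname{Ind}}
\nc{\ch}{\operatorname{ch}}
\nc{\sgn}{\operatorname{sgn}}
\nc{\num}{\operatorname{num}}
\nc{\Ree}{\operatorname{Re}}
\nc{\Gr}{\operatorname{Gr}}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thm}{Theorem}
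\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}
\setcounter{section}{-1}

\title[Verlinde formula for affine Lie superalgebras]{Rigidity and the
Verlinde formula for affine Lie superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the integrable modules of a positive integral level over the
affinization of a basic Lie superalgebra $\fg$ with non-zero Killing form
constitute a ribbon category, and we find its fusion rules. The Grothendieck
ring is the character ring of $\fg$ modulo the annihilator of the
Kac--Wakimoto numerator. Rigidity is proved for all basic Lie superalgebras
and all non-critical levels.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $\fg$ be a simple Lie algebra or a simple basic Lie superalgebra over
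$\CC$, with a Cartan subalgebra $\fh$ and a non-degenerate invariant form
$(-,-)$. Let $2h^\vee$ be the eigenvalue of the Casimir element $\Omega$ on
$\fg$. We consider modules over the affinization $\fhg$ of a level $k$ with
$$\kappa:=k+h^\vee\not=0.$$
Denote by $\cF$ the category of finite-dimensional $\fg$-modules with a
diagonal action of $\fh$. For a simple $V\in\cF$ let $L(V)$ be the simple
$\fhg$-module generated by a copy of $V$ which is killed by $t\fg[t]$. Thus
$L:=L(\CC)$ is the simple affine vertex superalgebra. Let $\cC_k$ be the
category of $L$-modules of finite length with a diagonal action of $\fh$ and
with composition factors of the form $L(V)$. In general $\cC_k$ is not
semisimple and has infinitely many simple objects.

\begin{thmA}
The category $\cC_k$ is closed under the fusion product $\bt$ and is a ribbon
category. The dual of a module is its contragredient. In particular, $\bt$ is
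exact on $\cC_k$.
\end{thmA}

So the Grothendieck group $\Gr(\cC_k)$, in which we identify each module with
its parity shift, is a commutative ring.

\subsection{}\label{setting}
Now assume that the Killing form of $\fg$ is non-zero and that $k$ is a
positive integer, in the following normalization. As in~\cite{G}, let
$\Delta^{\#}$ be the set of even roots of positive square length for the
Killing form, and let $\fg^{\#}$ be the corresponding simple Lie algebra. Its
highest root $\theta$ is given square length $2$; then $h^\vee>0$. In this
case $\cC_k$ is the category of finitely generated integrable modules of
level $k$, see~\ref{integrable}.

Let $\Gamma$ be the lattice spanned by the long roots in $\Delta^{\#}$, and
let $t_\gamma$, $\gamma\in\Gamma$, be the corresponding translations. Fix a
set of positive roots $\Delta_+$ in the root system $\Delta$ of $\fg$. Let
$\rho$ be the Weyl vector, $\hat\rho:=\rho+h^\vee\Lambda_0$, and let
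$R=R_0/R_1$ and $\hat R$ be the Weyl denominators of $\fg$ and $\fhg$. Here
$R_0$ and $R_1$ are the products of $1-e^{-\alpha}$ over the even and of
$1+e^{-\alpha}$ over the odd positive roots. The module $L=L(k\Lambda_0)$
satisfies
\begin{equation}\label{vac}
\hat Re^{\hat\rho}\ch L(k\Lambda_0)=
\sum_{\gamma\in\Gamma}t_\gamma\bigl(Re^{\hat\rho+k\Lambda_0}\bigr).
\end{equation}
For $k=0$ this is the Weyl denominator identity, conjectured by Kac and
Wakimoto~\cite{KW1} and proved by Gorelik~\cite{G}. For $k>0$ it is a case of
the character formula of Gorelik and Kac~\cite{GK}. For Lie algebras,
formula~(\ref{vac}) determines the fusion rules through the Verlinde formula.
We prove that this remains true for Lie superalgebras.

We grade characters by the Sugawara operator $L_0$, put $q=e^{-\delta}$ and
omit the factor $e^{k\Lambda_0}$. For $M\in\cC_k$ one has (see~\ref{numer})
\begin{equation}\label{defnum}
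\hat Re^{\rho}\ch M=\sum_{\nu\in\fh^*}a_\nu(M)e^\nu q^{h(\nu)},\qquad
h(\nu):=\frac{(\nu,\nu)-(\rho,\rho)}{2\kappa}.
\end{equation}
We call the formal sum $\num(M):=\sum a_\nu(M)e^\nu$ the {\em numerator} of
$M$. It determines $\ch M$, so $\num$ is injective on $\Gr(\cC_k)$.

Let $\cX\subset\ZZ[\fh^*]$ be the ring spanned by the characters of the
modules in $\cF$. Let $P_k$ be the set of simple $V\in\cF$, up to isomorphism
and parity shift, such that $(\mu,\theta)\leq k$ for every weight $\mu$ of $V$.

\begin{thmB}
There is a unique ring homomorphism $\varphi:\cX\to\Gr(\cC_k)$ such that
\begin{equation}\label{main}
\num\bigl(\varphi(f)x\bigr)=f\cdot\num(x)\quad
\text{for all }f\in\cX,\ x\in\Gr(\cC_k).
\end{equation}
The elements $\varphi(\ch V)$, $V\in P_k$, form a $\ZZ$-basis of
$\Gr(\cC_k)$. In particular,
$$\Gr(\cC_k)\cong\cX/\{f\in\cX|\ f\cdot\num(L)=0\},$$
where $\num(L)$ is given by~(\ref{vac}).
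\end{thmB}

Thus for $M,N\in\cC_k$ one can write $\num(M)=f\num(L)$ with $f\in\cX$, and
then $\num(M\bt N)=f\num(N)$. This determines the composition factors of
$M\bt N$ from the characters. It does not describe the extensions between
these factors.

The theorem implies a formula of the customary shape. The series
$R_1\num(M)=\sum b_\nu e^\nu$ turns out to be $\kappa\Gamma$-periodic, with
finite support modulo $\kappa\Gamma$. For $\xi\in\fh^*$ with
$\kappa(\xi,\Gamma)\subset\ZZ$ set
$S_M(\xi):=\sum_{\nu\in\fh^*/\kappa\Gamma}b_\nu e^{2\pi i(\nu,\xi)}$.
For a Lie algebra and a simple $M$ these numbers form, up to a common factor,
a row of the modular $S$-matrix.

\begin{cor}[Verlinde formula]
For all $M,N\in\cC_k$ one has
$$S_{M\bt N}(\xi)\,S_L(\xi)=S_M(\xi)\,S_N(\xi).$$
\end{cor}

\subsection{}
For Lie algebras, Theorem B is the formula of Verlinde~\cite{V} in the form of
Kac and Walton \cite{K},\cite{W}; see \cite{TUY},\cite{F},\cite{T} for proofs.
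Theorem A for Lie algebras was proved in~\cite{H1} for positive integral $k$
and in~\cite{KL} for almost all negative $\kappa$. For Lie superalgebras, the
results known to us concern $\osp(1|2n)$ (\cite{CGL},\cite{CMY2}), and
$\fgl(1|1)$ together with $\fsl(2|1)$ at the levels $1$ and $-1/2$
(\cite{CMY1}). Verlinde formulas for non-semisimple categories were proposed
by Creutzig and Ridout~\cite{CR}.

The usual proofs of the Verlinde formula use semisimplicity or modular
invariance, and both fail here. We take the existence of the fusion product
from Huang~\cite{H2}, see~\ref{huang}. The proof of Theorem A adapts the
braid counting argument of Etingof and Penneys~\cite{EP}. They require the
unit object to be a direct summand of the product of a module and its
contragredient. This often fails in $\cC_k$, and we replace the summand by
the kernel of a pairing. Rigidity then implies that the derived fusion product
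with a Weyl module commutes with $\bt$, and Theorem B follows by taking Euler
characteristics.

\section{The fusion product}\label{sect1}
In this section and the next one, $\fg$ is arbitrary and $\kappa\not=0$. All
morphisms are even.

\subsection{Modules}
Let $\cA$ be the abelian category of $\fhg$-modules of level $k$ with a
diagonal action of $\fh$ which are unions of finite-dimensional
$\fg[t]$-submodules with a nilpotent action of $t\fg[t]$. The operator $L_0$
acts locally finitely on $M\in\cA$. We denote its generalized eigenspaces by
$M_h$ and call $h$ the {\em energy}. We call $M$ {\em ordinary} if each $M_h$
is finite-dimensional and the energies lie in finitely many sets
$h+\ZZ_{\geq0}$. The contragredient $DM$ of an ordinary module is ordinary,
and $DL(V)\cong L(V^*)$.

For $V\in\cF$ let $W(V)$ be the Weyl module, induced from $V$ with the zero
action of $t\fg[t]$. If $V$ is simple, its energy $h_V$ is given by
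$\Omega|_V=2\kappa h_V$. The module $\cV:=W(\CC)$ is the universal affine
vertex superalgebra. Let $\cW$ be the category of modules having a finite
filtration whose quotients are Weyl modules, and let $\cK$ be the category of
finitely generated modules in $\cA$. A module in $\cK$ is a quotient of a
module induced from a finite-dimensional $\fg[t]$-submodule, and this induced
module lies in $\cW$.

\subsubsection{}\label{hom}
Set $\fu:=t^{-1}\fg[t^{-1}]$. We need three standard facts about an ordinary
module $M$.

(a) {\em $M\in\cW$ if and only if $\dim H_0(\fu,M)<\infty$ and
$H_1(\fu,M)=0$.} Indeed, these conditions say that the graded $U(\fu)$-module
$M$ is free of finite rank. In that case a lowest energy component generates a
Weyl module and the quotient is free of smaller rank.

(b) {\em $L_0$ acts on $H_j(\fu,M)$ as $\Omega/2\kappa$.} For $j=0$ this
follows from the Sugawara formula. The general case follows by dimension
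shifting, since each module in $\cA$ is a quotient of a direct sum of modules
in $\cW$.

(c) {\em $\Hom(M,DW(V))=\Hom_\fg(H_0(\fu,M),V^*)$}, since both sides equal
$\Hom(W(V),DM)$.

By (a), $\cW$ is closed under extensions, direct summands and kernels of
surjections.

\subsection{The monoidal structure}
\subsubsection{}\label{huang}
\begin{thm}[\cite{H2}]
The category $\cK$ is a braided monoidal category with the unit $\cV$ and the
twist $e^{2\pi iL_0}$. For $M,N\in\cK$ and an ordinary $Z$, the space
$\Hom(M\bt N,Z)$ is naturally isomorphic to the space of even logarithmic
intertwining operators of type $\binom{Z}{M\,N}$.
\end{thm}

This is proved in~\cite{H2}, extending~\cite{HLZ}, for the $C_1$-cofinite
grading-restricted generalized modules over any vertex operator algebra.
For $\cV$, being $C_1$-cofinite means being finitely generated, and a diagonal
action of $\fh$ is inherited by $M\bt N$. The module $Z$ need not be finitely
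generated, because the image of an intertwining operator is~\cite{M}. These
sources are written for vertex algebras. We use them for vertex superalgebras
with the usual rule of signs, following \cite{CKM},\cite{CMY1}.

\subsubsection{}\label{coinv}
Let $\gout:=\fg\otimes\CC[t^{\pm1},(t-1)^{-1}]$ act on $M\otimes N\otimes Z$
through the Laurent expansions at $1,0,\infty$. Intertwining operators are the
same as $\gout$-invariant trilinear forms (\cite{HLZ}, Sect.~4, and
\cite{FB}, Sect.~9.3). Thus, naturally in $M,N\in\cK$ and in ordinary $Z$,
\begin{equation}\label{F1}
\Hom(M\bt N,DZ)\cong\Hom_{\gout}(M\otimes N\otimes Z,\CC).
\end{equation}
Consequently, for any submodule $M'\subset M$, the module $(M/M')\bt N$ is the
quotient of $M\bt N$ by the images of $X\bt N$ for the finitely generated
$X\subset M'$. We extend $\bt$ to $\cA$ as the direct limit over finitely
generated submodules. It is then right exact in each variable.

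Write $L=\cV/J$. A module $M$ is an $L$-module if and only if the map
$M\bt J\to M\bt\cV=M$ is zero. Hence the $L$-modules in $\cK$ form a braided
monoidal category $\cK_L$ with the unit $L$. Since $DL\cong L$, the symmetries
of intertwining operators (\cite{HLZ}, Sect.~3) give natural isomorphisms
\begin{equation}\label{F2}
\Hom(X\bt Y,L)\cong\Hom(X,DY)\cong\Hom(Y,DX),\qquad X,Y\in\cK_L.
\end{equation}

\subsection{Products of Weyl modules}
For Lie algebras and negative $\kappa$ the next lemma goes back to~\cite{KL}.

\subsubsection{}\label{lemW}
\begin{lem}
(i) $H_0(\fu,W(V)\bt W(V'))\cong V\otimes V'$ as $\fg$-modules.

(ii) If $Q,Q'\in\cW$, then $Q\bt Q'\in\cW$.

(iii) In each variable, $\bt$ preserves short exact sequences in $\cW$.
\end{lem}
\begin{proof}
The triples of $\fg$-valued Laurent series at $1,0,\infty$ are spanned by
$\gout$ and by the triples of Taylor series, and these two subalgebras meet in
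$\fg$. So the $\gout$-module $W(V)\otimes W(V')\otimes W(V'')$ is induced from
the $\fg$-module $V\otimes V'\otimes V''$, and
$$H_j\bigl(\gout,\fg_{\ol0};W(V)\otimes W(V')\otimes W(V'')\bigr)=
H_j(\fg,\fg_{\ol0};V\otimes V'\otimes V'').$$
Take $j=0$. By~(\ref{F1}) and~\ref{hom}(c), the two modules in (i) have the
same morphisms to $(V'')^*$, naturally in $V''\in\cF$. This proves (i).

Let $P\in\cF$ be induced from $\fg_{\ol0}$. Then so is $V\otimes V'\otimes P$,
and its higher relative homology vanishes. Therefore
\begin{equation}\label{H1}
H_1\bigl(\gout,\fg_{\ol0};Q\otimes Q'\otimes W(P)\bigr)=0.
\end{equation}
Note that each module in $\cF$ embeds in some $P^*$.

Set $M:=Q\bt Q'$ and take an extension $0\to DW(P)\to Y\to M\to0$ in $\cA$.
Apply~(\ref{H1}) and~(\ref{F1}) to the sequence $0\to DM\to DY\to W(P)\to0$.
We find that $\Hom(M,Y)\to\Hom(M,M)$ is onto, so the extension splits. Now
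write $M=Q''/K$ with $Q''\in\cW$. By the above, every morphism $K\to DW(P)$
extends to $Q''$. By~\ref{hom}(c), the map $H_0(\fu,K)\to H_0(\fu,Q'')$ is
then injective. Its kernel is $H_1(\fu,M)$, so (ii) follows from~\ref{hom}(a).

By (\ref{H1}), (\ref{F1}) and~\ref{hom}(c), the functor
$Q\mapsto H_0(\fu,Q\bt Q')$ is exact on $\cW$. The modules $Q\bt Q'$ are
graded and free over $U(\fu)$, so this gives (iii).
\end{proof}

\subsubsection{}
Let $M,N\in\cK$ be quotients of $Q,Q'\in\cW$, and set
$C:=\dim H_0(\fu,Q)\cdot\dim H_0(\fu,Q')$. By the lemma,
$H_0(\fu,Q^{\bt n}\bt(Q')^{\bt n})$ has dimension $C^n$. Since $L\subset D\cV$,
we obtain from~\ref{hom}(c)
\begin{equation}\label{growth}
\dim\Hom(M^{\bt n}\bt N^{\bt n},L)\leq C^n.
\end{equation}

\section{Proof of Theorem A}\label{sect2}

\subsection{Notation}
We work in $\cK_L$, suppress the associativity and unit constraints, and write
$XY$ for $X\bt Y$. The braiding is denoted by $c$. For finitely generated
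submodules $X'\subset X$, $Y'\subset Y$, the {\em restriction} of a morphism
from $XY$ to $X'Y'$ is its composition with $X'Y'\to XY$. By~(\ref{F2}), a
morphism $XY\to L$ is an invariant pairing of $X$ and $Y$, and its restriction
to $X'Y'$ is zero if and only if $X'$ is orthogonal to $Y'$. We often use that
a non-zero morphism to $L$ is surjective and that a product of surjections is
surjective.

Fix a non-zero $M\in\cK_L$ such that $N:=DM$ is also finitely generated. Let
$e:MN\to L$ and $e':NM\to L$ be the canonical pairings. By~(\ref{F2}), they
are {\em perfect}: composition with them gives bijections
$$\Hom(XN,L)\cong\Hom(X,M)\cong\Hom(NX,L),\qquad \Hom(MX,L)\cong\Hom(X,N).$$

Define $e_n:M^nN^n\to L$ by $e_1:=e$ and $e_n:=e_{n-1}(1\bt e\bt1)$. For
$f\in\End(M^n)$ set $\langle f\rangle:=e_n(f\bt1)$, and let $d_n$ be the rank
of the linear map $f\mapsto\langle f\rangle$. Clearly $\langle f\rangle=0$
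implies $\langle fg\rangle=0$ for all $g$. By~(\ref{growth}),
\begin{equation}\label{dn}
d_n<n!\quad\text{for large }n.
\end{equation}
Let $\sigma_1,\ldots,\sigma_{n-1}\in\End(M^n)$ be the braidings of adjacent
factors.

\subsubsection{}\label{lemlength}
\begin{lem}
The module $M$ has finite length.
\end{lem}
\begin{proof}
Let $M_0\supsetneq M_1\supsetneq\dots\supsetneq M_n$ be submodules of $M$.
Choose finitely generated $X_i\subset M_{i-1}$ and $Y_i\subset M_i^\perp$
which are not orthogonal. Then $X_j$ is orthogonal to $Y_i$ for $j>i$.

For a braid $\sigma$ consider the restriction of $\langle\sigma\rangle$ to
$X_1\cdots X_nY_n\cdots Y_1$. For $\sigma=1$ it is surjective. If $\sigma$
induces a non-trivial permutation, it pairs some $X_j$ with $Y_i$ where $j>i$,
so the restriction is zero by naturality of the braiding. Choose a braid
$\sigma_w$ over each $w\in S_n$. If $\langle\sum a_w\sigma_w\rangle=0$, we
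multiply by $\sigma_y^{-1}$ on the right and restrict, and get $a_y=0$. Hence
$d_n\geq n!$, and~(\ref{dn}) bounds $n$.
\end{proof}

\subsection{The kernel $K$}\label{K}
Set $A:=MN$ and
$$z:=1_M\bt e':AM\to M,\qquad z':=e'\bt1_N:NA\to N,$$
$$m:=z\bt1_N=1_M\bt z':AA\to A.$$
Let $K\subset A$ be the left kernel of the pairing $em:AA\to L$. Since $e$ is
perfect, the restriction of $z$ to $XM$ is zero for every finitely generated
$X\subset K$.

\subsubsection{}\label{lemK}
\begin{lem}
The morphism $e:A\to L$ vanishes on $K$.
\end{lem}
\begin{proof}
Otherwise there is a finitely generated $X\subset K$ such that
$\veps:=e\iota$ is surjective, where $\iota:X\to A$ is the inclusion. For
$f\in\End(M^n)$ set
$$\tau(f):=(1\bt e)(f\bt1_N)(1\bt\iota):\ M^{n-1}X\to M^{n-1}.$$
Then $\langle f\rangle(1\bt\iota\bt1)=e_{n-1}(\tau(f)\bt1)$, and for
$a,b\in\End(M^{n-1})$ one has
$$\tau(a\bt1)=a\bt\veps,\qquad
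\tau\bigl((a\bt1)f(b\bt1)\bigr)=a\,\tau(f)\,(b\bt1_X).$$

We claim that $\tau(\sigma_{n-1}^{\pm1})=0$. It is enough to take $n=2$. By
the hexagon axiom and naturality,
$$\tau(c_{M,M})=(1_M\bt e\,c_{M,N}^{-1})(\iota\bt1_M)\,c_{M,X}.$$
Since $e'$ is perfect, $e\,c_{M,N}^{-1}=e'(1_N\bt g)$ for some $g\in\End(M)$.
Hence $\tau(c_{M,M})=z(\iota\bt g)c_{M,X}$, which is zero by~\ref{K}. The same
computation for the reversed braiding gives $\tau(c_{M,M}^{-1})=0$.

Set $s_j:=\sigma_{n-1}\sigma_{n-2}\cdots\sigma_j$ for $j<n$, and $s_n:=1$. The
braid relations give $s_j\sigma_l=\sigma_{l-1}s_j$ for $l>j$. Thus
$$s_js_i^{-1}=\sigma_{i-1}^{-1}\cdots\sigma_{n-2}^{-1}s_j\qquad(j<i).$$
This word and its inverse contain $\sigma_{n-1}^{\pm1}$ exactly once.
Therefore $\tau(s_js_i^{-1})=0$ for all $j\not=i$.

Suppose that $\langle\sum_{j=1}^n(f_j\bt1)s_j\rangle=0$ with
$f_j\in\End(M^{n-1})$. Multiply by $s_i^{-1}$ on the right and compose with
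$1\bt\iota\bt1$. We get $\langle f_i\rangle(1\bt\veps\bt1)=0$, so
$\langle f_i\rangle=0$. This proves $d_n\geq nd_{n-1}$. Since $d_1\geq1$, it
contradicts~(\ref{dn}).
\end{proof}

\subsubsection{}\label{lemrigid}
\begin{lem}
The module $N$ is a dual object of $M$, with the evaluation $e'$.
\end{lem}
\begin{proof}
Apply the isomorphism $\Hom(AY,L)\cong\Hom(Y,DA)$ to $em:AA\to L$ and to
$e:AL\to L$. We obtain $\beta:A\to DA$ and an embedding $u:L\to DA$. The
annihilators in $A$ of their images are $K$ and $\ker e$. By
Lemma~\ref{lemK}, $u(L)\subset\beta(A)$. Choose a finitely generated
$Y\subset A$ with $\beta(Y)=u(L)$, and write $\beta|_Y=u\pi$, where
$\pi:Y\to L$ is surjective. The restriction of $em$ to $AY$ is $e\bt\pi$.
Since $e$ is perfect, it follows that
\begin{equation}\label{zig}
z'|_{NY}=1_N\bt\pi.
\end{equation}

Let $X\subset K$ be finitely generated, with the inclusion $\iota:X\to A$. The
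restriction of $m$ to $XY$ is zero by~\ref{K} and is equal to $\iota\bt\pi$
by~(\ref{zig}). Since $1_X\bt\pi$ is surjective, $X=0$. Thus $K=0$ and $\beta$
is surjective. The energy components of $A$ and $DA$ have the same finite
dimension, so $\beta$ is bijective and $\pi$ is an isomorphism.

Let $\eta:L\to Y\subset MN$ be the inverse of $\pi$. By~(\ref{zig}),
$(e'\bt1_N)(1_N\bt\eta)=1_N$. Hence $g:=(1_M\bt e')(\eta\bt1_M)$ satisfies
$e'(1_N\bt g)=e'$, and so $g=1_M$.
\end{proof}

\subsection{End of the proof}
Let $M,M'\in\cC_k$. Their contragredients have finite length, so both modules
have duals by Lemma~\ref{lemrigid}. Hence $Z:=M\bt M'$ has the dual
$Z^*=DM'\bt DM\in\cK_L$. For $X\in\cK_L$ one has, naturally,
$$\Hom(X,Z^*)\cong\Hom(X\bt Z,L)\cong\Hom(X,DZ).$$
Every module is the union of its finitely generated submodules, so the
resulting map $Z^*\to DZ$ is an isomorphism. Thus $DZ$ is finitely generated,
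and $Z\in\cC_k$ by Lemma~\ref{lemlength}.

So $\cC_k$ is a rigid braided category, and $\bt$ is exact on it. By
naturality of~(\ref{F2}), the dual of a morphism is its contragredient. The
contragredient of $e^{2\pi iL_0}$ is $e^{2\pi iL_0}$, so $\cC_k$ is ribbon.
\qed

\subsubsection{}
\begin{rem}
This section uses only right exactness, the simplicity of $L$, (\ref{F2})
and~(\ref{growth}). So it also applies to the modules over a simple
self-contragredient $C_2$-cofinite vertex operator algebra of CFT type.
There~(\ref{growth}) holds because all modules have finite length and there
are finitely many simple ones.
\end{rem}

\section{Proof of Theorem B}
From now on we make the assumptions of~\ref{setting}. A {\em coset} means a
coset of $\ZZ\Delta$ in $\fh^*$, and $c$ denotes various positive constants.

\subsection{Integrable modules}\label{integrable}
A module in $\cA$ is called {\em integrable} if it is integrable over the
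affinization of $\fg^{\#}$, see~\cite{KW2}. By~\cite{GS}, these are exactly
the $L$-modules in $\cA$. So the set of pairs (weight, energy) of an
$L$-module is stable under the maps
\begin{equation}\label{transl}
(\mu,h)\mapsto\bigl(\mu+k\gamma,\ h+(\mu,\gamma)+k|\gamma|^2/2\bigr),
\qquad\gamma\in\Gamma.
\end{equation}
Write a weight as $\mu=\mu^{\#}+\mu'$, where $\mu^{\#}\in\mathbb R\Delta^{\#}$
and $(\mu',\Delta^{\#})=0$. A simple $V\in\cF$ lies in $P_k$ if and only if
all its weights satisfy
\begin{equation}\label{alcove}
(\mu,\gamma)+k|\gamma|^2/2\geq0\quad\text{for all }\gamma\in\Gamma,
\end{equation}
because the Voronoi cell of $\Gamma$ is the union of the alcoves containing
$0$. By~(\ref{transl}), if $M$ is an ordinary $L$-module and the energy $h$
has the smallest real part, then all composition factors of the $\fg$-module
$M_h$ lie in $P_k$.

The form is negative definite on the orthogonal complement of $\Delta^{\#}$ in
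$\mathbb R\Delta$, see~\cite{G}. Hence, for $V$ simple with the highest weight
$\lambda$ in a fixed coset, and for any norm on $\fh^*$,
\begin{equation}\label{neg}
2\kappa\Ree h_V=\Ree(\lambda,\lambda+2\rho)\leq
(|\lambda^{\#}|+c)^2-\|\lambda'\|^2/c.
\end{equation}

\subsubsection{}\label{lemfin}
\begin{lem}
(i) For each real $a$, only finitely many $V\in P_k$ with weights in a given
coset satisfy $\Ree h_V\geq a$.

(ii) An ordinary $L$-module with weights in finitely many cosets lies in
$\cC_k$.

(iii) For $N\in\cC_k$ each space $H_j(\fu,N)$ is finite-dimensional.
\end{lem}
\begin{proof}
For $V\in P_k$ the vector $\lambda^{\#}$ is bounded, so (i) follows
from~(\ref{neg}). In (ii), part (i) shows that each non-zero subquotient has
an energy with real part at most $c$. So the length of the module is at most
the total dimension of its components with such energies.

Let $(\mu,h)$ occur in $N$. Apply~(\ref{transl}) with $\gamma$ nearest to
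$-\mu^{\#}/k$. The energies are bounded below, so
$|\mu^{\#}|^2\leq2k\Ree h+c$. Now let $\lambda$ be the highest weight of a
composition factor $V$ of $H_j(\fu,N)_h$. It is a weight of
$(\Lambda^j\fu\otimes N)_h$, so $|\lambda^{\#}|\leq(2k\Ree h+c)^{1/2}+cj$. By
\ref{hom}(b), $h=h_V$. Since $\kappa>k$, the inequality~(\ref{neg}) bounds
$\Ree h$ from above. This proves (iii).
\end{proof}

\subsubsection{}\label{lemres}
\begin{lem}
Each $N\in\cC_k$ has a resolution $B(N)=(\dots\to B_1\to B_0)$ by modules in
$\cW$ such that the energies of $B_n$ have real part at least $n-c$ and the
weights of $B_n$ lie in the same cosets as the weights of $N$.
\end{lem}
\begin{proof}
Let $a$ be the smallest real part of an energy of $N$. For large $b$ the
$\fg[t]$-module $E:=\bigoplus_{\Ree h\leq b}N_h$ generates $N$. Its grading
by energy extends to a grading of the induced module $\Ind E\in\cW$; let $d$
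be the grading operator. Then $L_0-d$ commutes with $\fhg$. Its generalized
kernel $B_0$ is a direct summand of $\Ind E$, lies in $\cW$ and maps onto $N$.

In the degrees with real part less than $a+1$, the module $\Ind E$ coincides
with $E$. So the energies of $N_1:=\ker(B_0\to N)$ have real part at least
$a+1$. By Lemma~\ref{lemfin}(iii), all $H_j(\fu,N_1)$ are finite-dimensional.
In particular $N_1$ is finitely generated, and we can repeat the construction.
\end{proof}

\subsection{The derived fusion product}\label{derived}
Let $D^-$ denote the derived category of complexes $\dots\to X_1\to X_0\to\dots$
which are bounded on the right, and let $\cH_i$ denote their homology. For
each surjection $X\to Q$ with $X\in\cA$, $Q\in\cW$, there is a morphism
$Q'\to X$ with $Q'\in\cW$ such that $Q'\to Q$ is surjective, and the kernel of
$Q'\to Q$ lies in $\cW$. Therefore $D^-(\cW)\to D^-(\cA)$ is fully faithful
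(\cite{Ke}, Sect.~12). In particular, $N\mapsto B(N)$ is a functor
$\cC_k\to D^-(\cW)$.

An acyclic complex in $\cW$ which is bounded on the right is spliced from
short exact sequences in $\cW$. By Lemma~\ref{lemW}, the product of complexes
thus makes $D^-(\cW)$ a monoidal category.

Let $Y_j=0$ for $j<0$. The product of the $i$-cycles of $X$ with $Y_0$ maps to
the $i$-cycles of $X\bt Y$. By right exactness this induces a map
\begin{equation}\label{kun}
\cH_i(X)\bt\cH_0(Y)\to\cH_i(X\bt Y),
\end{equation}
which is natural in $X$ and $Y$.

Fix a simple $V\in\cF$ and set
$$F_i(N):=\cH_i\bigl(W(V)\bt B(N)\bigr),\qquad N\in\cC_k.$$

\subsubsection{}\label{propF}
\begin{prop}
One has $F_i(N)\in\cC_k$ and $F_i(N)\cong F_i(L)\bt N$.
\end{prop}
\begin{proof}
Let $Q\to\cV$ be a morphism with $Q\in\cW$ and with image in $J$. The
composition of $B(N)\bt Q\to B(N)$ with the quasi-isomorphism $B(N)\to N$
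factors through the zero map $N\bt Q\to N$. So $B(N)\bt Q\to B(N)$ is zero in
$D^-(\cA)$, hence in $D^-(\cW)$. Multiplying by $W(V)$ and using~(\ref{kun}),
we see that $F_i(N)\bt Q\to F_i(N)$ is zero. Thus $F_i(N)$ is an $L$-module.
It is a subquotient of a module in $\cW$, so it lies in $\cC_k$ by
Lemma~\ref{lemfin}(ii).

For $N,N'\in\cC_k$ the complex $B(N)\bt B(N')$ has $\cH_0=N\bt N'$. So there
is a unique morphism $B(N)\bt B(N')\to B(N\bt N')$ in $D^-(\cW)$ inducing the
identity on $\cH_0$. Together with~(\ref{kun}) it gives natural maps
$$m_{N,N'}:F_i(N)\bt N'\to F_i(N\bt N').$$
They are associative, since the maps~(\ref{kun}) are associative and a
morphism $B(N)\bt B(N')\bt B(N'')\to B(N\bt N'\bt N'')$ is determined by its
action on $\cH_0$. Naturality of~(\ref{kun}) with respect to $\cV\to B(L)$
shows that $m_{N,L}$ is the identity.

By Theorem A, $N$ has a dual. This forces $m_{L,N}$ to be invertible, by a
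standard argument (see~\cite{DSS}). Its inverse is
$$F_i(N)\to F_i(N)\bt DN\bt N\to F_i(N\bt DN)\bt N\to F_i(L)\bt N,$$
where the arrows are given by the coevaluation, by $m_{N,DN}$ and by the
evaluation. Indeed, by naturality and associativity of $m$, both compositions
reduce to the identity
$(\mathrm{ev}\bt1_N)(1_N\bt\mathrm{coev})=1_N$.
\end{proof}

\subsubsection{}\label{lembound}
\begin{lem}
One has $F_i(L)=0$ for large $i$.
\end{lem}
\begin{proof}
Set $F_i:=F_i(L)$ and $E_n:=H_0(\fu,W(V)\bt B_n)$, where $B=B(L)$. The modules
$W(V)\bt B_n$ are free over $U(\fu)$, so there is a spectral sequence
$$H_j(\fu,F_i)\Longrightarrow\cH_{i+j}(E),$$
compatible with the actions of $\fg$ and $L_0$. By Lemmas~\ref{lemW}
and~\ref{lemres}, $E_n$ is filtered by modules $V\otimes V'$, where $V'$ is
simple, has weights in $\ZZ\Delta$, and $\Ree h_{V'}\geq n-c$.

Suppose that $V''\in P_k$ is a composition factor of $V\otimes V'$. The module
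$P:=\Ind_{\fg_{\ol0}}^{\fg}V''$ is projective in $\cF$ and maps onto $V''$.
Hence $\Hom_\fg(P,V\otimes V')\not=0$, and $V'$ is a quotient of
$V^*\otimes P$. This bounds $|\mu^{\#}|$ for the weights $\mu$ of $V'$,
independently of $V''$. By~(\ref{neg}), it bounds $\Ree h_{V'}$. Thus there is
$n_0$ such that $E_n$ has no composition factors in $P_k$ for $n>n_0$.

For $F_i\not=0$ let $a_i$ be the smallest real part of an energy of $F_i$. A
corresponding energy component embeds in $H_0(\fu,F_i)$, and its composition
factors lie in $P_k$. For $i>n_0$ it cannot survive in the spectral sequence.
So it receives a non-zero differential from a subquotient of
$H_r(\fu,F_{i'})$, where $r\geq2$ and $i'=i-r+1$. Then $a_i\geq a_{i'}+r$,
so $a_i-i>a_{i'}-i'$. By induction, the numbers $a_i-i$ are bounded below. On
the other hand, the weights of all $F_i$ lie in one coset, so the $a_i$ are
bounded above by Lemma~\ref{lemfin}(i). The lemma follows.
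\end{proof}

\subsection{Numerators}\label{numer}
Let $\fn_-\subset\fg$ be the negative nilpotent subalgebra and set
$\hat\fn_-:=\fn_-\oplus\fu$. For a simple $V'\in\cF$, the Casselman--Osborne
lemma for $\Omega$ gives
\begin{equation}\label{CO}
H_\bullet(\fn_-,V')_{\nu-\rho}\not=0\ \Longrightarrow\ h(\nu)=h_{V'}.
\end{equation}
Let $M$ be ordinary. By (\ref{CO}), \ref{hom}(b) and the Hochschild--Serre
spectral sequence, the weight space $H_\bullet(\hat\fn_-,M)_{\nu-\rho}$ has the
single energy $h(\nu)$, and so it is finite-dimensional. The Euler
characteristic of the standard complex is $\hat R\ch M$. This
proves~(\ref{defnum}) for $M$, with
$$a_\nu(M)=\sum_j(-1)^j\dim H_j(\hat\fn_-,M)_{\nu-\rho}.$$
For $Q\in\cW$ one has $H_j(\hat\fn_-,Q)=H_j(\fn_-,H_0(\fu,Q))$, and hence
$\num(Q)=Re^\rho\ch H_0(\fu,Q)$, where the last character is that of a
$\fg$-module.

\subsubsection{}\label{lemeuler}
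\begin{lem}
For $N\in\cC_k$ one has $\sum_i(-1)^i\num(F_i(N))=\ch V\cdot\num(N)$.
\end{lem}
\begin{proof}
The sum is finite by Proposition~\ref{propF} and Lemma~\ref{lembound}. Set
$B:=B(N)$ and $X:=W(V)\bt B$. By Lemma~\ref{lemW},
$\num(X_n)=\ch V\cdot\num(B_n)$.

Fix $\nu$ and suppose that $H_\bullet(\hat\fn_-,X_n)_{\nu-\rho}\not=0$. Then
$H_\bullet(\fn_-,V\otimes V')_{\nu-\rho}\not=0$ for a simple $V'$ with
$\Ree h_{V'}\geq n-c$. Filter $V$ by $(\fh\oplus\fn_-)$-submodules with
one-dimensional quotients. By~(\ref{CO}), $h_{V'}=h(\nu-\mu)$ for a weight
$\mu$ of $V$. This bounds $n$.

Thus each of the two spectral sequences for the hyperhomology
$H_\bullet(\hat\fn_-,X)_{\nu-\rho}$ has a page of finite total dimension.
Comparing their Euler characteristics, we get
$$\sum_i(-1)^ia_\nu(F_i(N))=\sum_n(-1)^na_\nu(X_n)
=\sum_\mu\dim V_\mu\sum_n(-1)^na_{\nu-\mu}(B_n).$$
The inner sum is $a_{\nu-\mu}(N)$, since $\ch N=\sum(-1)^n\ch B_n$.
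\end{proof}

\subsubsection{}
Define a linear map $\varphi:\cX\to\Gr(\cC_k)$ on the characters of simple
modules by
$$\varphi(\ch V):=\sum_i(-1)^i[F_i(L)].$$
Proposition~\ref{propF} and Lemma~\ref{lemeuler} give~(\ref{main}). In
particular, $\num(\varphi(f))=f\num(L)$. Since $\num$ is injective, this
determines $\varphi$, gives $\varphi(1)=[L]$, and shows that $\ker\varphi$ is
the annihilator of $\num(L)$. Both $\varphi(f)\varphi(f')$ and $\varphi(ff')$
have the numerator $ff'\num(L)$, so $\varphi$ is a ring homomorphism.

\subsection{The basis}\label{basis}
For $\gamma\in\Gamma$ let $\Delta_+^\gamma$ be the set of $\alpha\in\Delta$
such that $t_\gamma\alpha=\alpha-(\alpha,\gamma)\delta$ is a positive root.
This is a set of positive roots of $\fg$; let $\rho_\gamma$ be its Weyl vector.
Let $R^\gamma$ be the expansion of the rational function $Re^\rho$ in powers
of $e^{-\alpha}$, $\alpha\in\Delta_+^\gamma$. Up to sign, $R^\gamma$ is
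$e^{\rho_\gamma}$ times the Weyl denominator for $\Delta_+^\gamma$.
Formula~(\ref{vac}) says that
\begin{equation}\label{numL}
\num(L)=\sum_{\gamma\in\Gamma}e^{\kappa\gamma}R^\gamma.
\end{equation}
Each exponent $\nu_0$ occurring in $R^\gamma$ satisfies
$(\nu_0,\gamma)\geq(\rho_\gamma,\gamma)$. Set
$$o(\gamma):=h^\vee|\gamma|^2/2+(\rho_\gamma,\gamma).$$
By Lemma~\ref{lemapp}, $o(\gamma)>0$ for $\gamma\not=0$.

Let $V\in P_k$, and let $e^\nu$ occur in $\ch V\cdot R^\gamma$. All Weyl
vectors have the same length, so~(\ref{CO}) for $\Delta_+^\gamma$ gives
$h(\nu)=h_V$. Write $\nu=\mu+\nu_0$, where $\mu$ is a weight of $V$ and $\nu_0$
occurs in $R^\gamma$. Using~(\ref{alcove}) we obtain
$$h(\nu+\kappa\gamma)-h_V=(\nu,\gamma)+\kappa|\gamma|^2/2
\geq(\mu,\gamma)+k|\gamma|^2/2+o(\gamma)\geq o(\gamma).$$
So in $\ch V\cdot\num(L)$ the term $\gamma=0$ has the energy $h_V$, and all
other terms have larger energy. Hence the character of $\varphi(\ch V)$ is
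$q^{h_V}\ch V$ plus higher powers of $q$. It follows that
$$\varphi(\ch V)=[L(V)]+\sum_{V'}c_{V'}[L(V')],\qquad c_{V'}\in\ZZ,$$
where $V'\in P_k$ has weights in the same coset as $V$ and
$\Ree h_{V'}>\Ree h_V$. In particular, the simple objects of $\cC_k$ are
exactly the $L(V)$ with $V\in P_k$. By Lemma~\ref{lemfin}(i), this
unitriangular system can be inverted in finitely many steps. This completes
the proof of Theorem B. \qed

\subsection{Proof of the Corollary}\label{pfcor}
Write $[M]=\varphi(f)$. One has $R_1R^\gamma=R_0e^\rho$ for each $\gamma$, so
(\ref{numL}) gives
$$R_1\num(M)=fR_0e^\rho\sum_{\gamma\in\Gamma}e^{\kappa\gamma}.$$
Hence $S_M(\xi)=f(\xi)S_L(\xi)$, where $f(\xi)$ is obtained by the substitution
$e^\nu\mapsto e^{2\pi i(\nu,\xi)}$. If $[N]=\varphi(f')$, then
$[M\bt N]=\varphi(ff')$, and the formula follows. \qed

\subsection{Example}
Let $\fg$ be $\fsl(m|1)$ or $\osp(2|2n)$. Then
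$\fg=\fg_{-1}\oplus\fg_{\ol0}\oplus\fg_1$ with
$\fg_{\ol0}=\fg^{\#}\oplus\CC$; let the roots of $\fg_1$ be positive. Let
$E_\lambda$ be the simple finite-dimensional $\fg_{\ol0}$-module of highest
weight $\lambda$. The corresponding Kac module has the character
$R_1\ch E_\lambda$. By~(\ref{numL}), $x_\lambda:=\varphi(R_1\ch E_\lambda)$
has the numerator
$$\sum_{\gamma\in\Gamma}\sum_{w\in W^{\#}}
\sgn(w)e^{w(\lambda+\rho)+\kappa\gamma},$$
where $W^{\#}$ is the Weyl group of $\fg^{\#}$. If $(\lambda,\theta)\leq k-1$
and $(\lambda+\rho,\beta)\notin\kappa\ZZ$ for all odd roots $\beta$, then
$x_\lambda$ is the class of a simple module, by the typical character
formula~\cite{GK}.

The dual Coxeter number of $\fg^{\#}$ is $h^\vee+1$. So $x_\lambda x_\mu$ is
computed as follows: decompose $E_\lambda\otimes E_\mu\otimes\Lambda\fg_{-1}$,
apply the classical Kac--Walton rule for $\fg^{\#}$ at the level $k-1$, and
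replace each $E_\nu$ by $x_\nu$.

\section{Appendix}

\subsection{}
We check the inequality needed in~\ref{basis}. Let $\Sigma_0$ and $\Sigma_1$
be the sums of $|(\alpha,\gamma)|$ over the even and over the odd positive
roots. By the definition of $\Delta_+^\gamma$,
$$2o(\gamma)=h^\vee|\gamma|^2-\Sigma_0+\Sigma_1.$$

\subsubsection{}\label{lemapp}
\begin{lem}
One has $o(\gamma)>0$ for each non-zero $\gamma\in\Gamma$.
\end{lem}

\subsection{Proof}
If $\fg$ is a Lie algebra, then
$h^\vee|\gamma|^2=\sum_{\alpha\in\Delta_+}(\alpha,\gamma)^2$. A non-zero
element of the coroot lattice is not minuscule, so $|(\alpha,\gamma)|\geq2$
for some $\alpha$, and $o(\gamma)>0$.

In the other cases we write $\Delta^{\#}$ in the standard way in terms of
vectors $\veps_i$. The numbers $g_i:=(\veps_i,\gamma)$ are integers. Set
$$s:=\sum_i|g_i|>0,\qquad r:=\sum_ig_i^2\geq s,\qquad
p:=\sum_{i<j}\min(|g_i|,|g_j|).$$

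\subsubsection{Case $\fsl(m|n)$, $m>n$}
Here $h^\vee=m-n$, $|\gamma|^2=r$, $\Sigma_0\leq(m-1)s$ and $\Sigma_1=ns$. So
$2o(\gamma)\geq h^\vee(r-s)+s>0$.

\subsubsection{Case $\osp(m|2n)$, $m>2n+2$}
Here $\fg^{\#}=\mathfrak{so}(m)$, $h^\vee=m-2n-2$, $|\gamma|^2=r$,
$\Sigma_0=(m-2)s-2p$ and $\Sigma_1=2ns$. So $2o(\gamma)=h^\vee(r-s)+2p$. This
vanishes only if $\gamma=\pm\veps_i$, and $\veps_i\notin\Gamma$.

\subsubsection{Case $\osp(m|2n)$, $m<2n+2$}
Here $\fg^{\#}=\mathfrak{sp}(2n)$, $h^\vee=n+1-m/2$, $|\gamma|^2=2r$,
$\Sigma_0=2ns-2p$ and $\Sigma_1=ms$. So $o(\gamma)=h^\vee(r-s)+s+p>0$.

\subsubsection{Case $F(4)$}
Here $\fg^{\#}=\mathfrak{so}(7)$, $h^\vee=3$ and $|\gamma|^2=r$. We may assume
that $g_1\geq g_2\geq g_3\geq0$, so that $g_1\geq1$. Then
$\Sigma_0=5g_1+3g_2+g_3$ and $\Sigma_1\geq4g_1$. So
$2o(\gamma)\geq3r-g_1-3g_2-g_3>0$.

\subsubsection{Case $G(3)$}
Here $\fg^{\#}=G_2$, with the short roots $\pm\veps_1,\pm\veps_2,\pm\veps_3$.
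One has $h^\vee=2$, $|\gamma|^2=r$, $\Sigma_0\leq3s$ and $\Sigma_1=2s$. So
$2o(\gamma)\geq2r-s>0$. \qed

\end{document}
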